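\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[a4paper,text={140mm,240mm},centering]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{thm}{section} \numberwithin{equation}{section}

\renewcommand{\P}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\U}{{\mathbb U}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\CH}{{\rm CH}}
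\newcommand{\GL}{{\rm GL}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Short rational equivalences]{Short rational equivalences on generic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the linear relations among few points in the Chow group of a generic hypersurface of degree $d$. In characteristic zero, a relation among at most $\ve d^2$ points is cut out by curves of small degree, and the exponent $2$ is optimal. In characteristic $p$ we prove the same for $\ve d^{3/2}$ points, and we extend the theorem of Voisin and Chen--Lewis--Sheng on pairs of points.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
This note is concerned with rational equivalence of zero-cycles on a hypersurface of large degree. By Mumford \cite{Mu1} and Roitman \cite{Ro}, the Chow group of such a hypersurface is too big to be parametrized by a variety. One can still try to list the linear relations between its points, ordered by the number of points involved.

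The oldest supply of relations goes back to Abel. Let $X\subset\P^{n+1}$ be a hypersurface of degree $d$ and dimension $n\ge 2$ over an algebraically closed field, with hyperplane class $h$. We call a zero-cycle with rational coefficients a {\it relation} if its class in $\CH_0(X)_\Q$ is a multiple of $h^n$. Relations of degree zero are thus the cycles which vanish in $\CH_0(X)_\Q$. If $\gamma$ is a one-cycle on $\P^{n+1}$ with no component in $X$, then
\begin{equation}\label{abel}
X\cdot\gamma=\deg(\gamma)\, h^n \quad\text{in }\CH_0(X)_\Q .
\end{equation}
If the support of $\gamma$ is a curve of degree $m$, this relation involves at most $md$ points.

Assume that $X$ is {\it generic}, that is, the coefficients of its equation are algebraically independent over the prime field. Over an uncountable field, a very general hypersurface is generic. We are interested in the converse of \eqref{abel}.

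\begin{prob}\label{problem}
Is every relation among few points of a generic hypersurface cut out by curves of correspondingly small degree?
\end{prob}

In characteristic zero the case of two points has been studied in depth. Voisin \cite{V1}, \cite{V2} shows that distinct points of $X$ are never rationally equivalent if $d\ge 2n+3$. She conjectured that $d\ge 2n+2$ suffices, and this sharp bound was proved by Chen--Lewis--Sheng \cite{CLS}. Both proofs are infinitesimal and Hodge theoretic. Riedl--Yang \cite{RY} recover Voisin's bound by a dimension count. Huang--Kadets--Martin \cite{HKM} treat a neighbouring question: they show that closed points of small degree over the field of definition of $X$ are cut out by curves.

In characteristic $p$ there are smooth unirational hypersurfaces of arbitrarily large degree \cite{SK}, so positivity of the canonical bundle alone does not separate points. On a generic hypersurface, both the points and the rational equivalence may depend inseparably on the equation of $X$. Riedl--Woolf \cite{RW} prove that $\CH_0(X)$ is not supported on a divisor for $d\ge n+2$, and Smith \cite{Sm} deduces a bound for the covering gonality. We know of no earlier analog of Voisin's theorem.

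Our main theorem, proved in Section~\ref{sec.main}, answers Problem~\ref{problem}.

\begin{thm}\label{MainThm}
For each $n\ge 2$ there is an $\ve>0$ with the following property. Let $X\subset\P^{n+1}$ be a generic hypersurface of degree $d$, and let $z$ be a zero-cycle on $X$ with rational coefficients whose support consists of $r$ points. Assume
\[
r\le \ve d^{2}\ \text{ in characteristic }0,\qquad r\le \ve d^{3/2}\ \text{ in characteristic }p .
\]
Then the following conditions are equivalent.
\begin{itemize}
\item[(a)] The cycle $z$ is a relation.
\item[(b)] One has $z=X\cdot\gamma$ for a one-cycle $\gamma$ with rational coefficients, whose support has degree at most $2r/d$ and has no component in $X$.
\end{itemize}
If $z$ is a relation with integer coefficients, then $\gamma$ can be taken with integer coefficients.
\end{thm}

For the shortest relations we have a precise result, which is proved in Section~\ref{sec.lines}.

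\begin{thm}\label{LineThm}
Let $X$ be generic of degree $d\ge 2n+2$, in any characteristic. A non-zero relation on $X$ involves at least $d-2n$ points. If it involves at most $\max(2,\,2d-4n-3)$ points, it is a multiple of $X\cdot\ell$ for a line $\ell$. In particular, distinct points of $X$ have distinct classes in $\CH_0(X)_\Q$.
\end{thm}

Some comments on these statements are in order.
\begin{itemize}
\item[(i)] The coefficients of $z$ are not bounded, and $\ve$ does not depend on the characteristic.
\item[(ii)] The exponent $2$ is optimal. For relations among $\binom{d-1}{2}+1$ points there is no bound at all on the support of $\gamma$, see Proposition~\ref{sharp}.
\item[(iii)] In characteristic $p$ we do not know whether the exponent $3/2$ can be replaced by $2$. We do show that a relation among $r\le\ve d^2$ points is supported on a curve of degree $O(r/d)$, see Theorem~\ref{support}. It follows that every curve on $X$ has geometric genus at least $\ve d^2-1$. This is the order of magnitude of Xu's bound for complex surfaces \cite{Xu}.
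\end{itemize}

\smallskip

The proofs proceed by mapping $X$ to a generic hypersurface $Y$ of higher dimension, on which a chosen point of the relation becomes generic. Forms of top degree on $Y$ then obstruct the rational equivalence. In Section~\ref{sec.forms} we show that this obstruction survives in characteristic $p$. The reason is that the forms on $Y$ are spanned by forms which lift to Milnor $K$-theory modulo every power of $p$.

Section~\ref{sec.ext} contains two extension lemmas. The first is a version of the Grassmannian technique of Riedl--Yang \cite{RY}. The second moves the remaining points of the relation into a fixed divisor of $Y$, where top forms do not see them. The idea of carrying a divisor along with the point is due to Smith \cite{Sm}. In Section~\ref{sec.sep} we apply it to non-linear maps, and obtain a Cayley--Bacharach property in all characteristics.

That small Cayley--Bacharach sets lie on curves of low degree is a familiar principle, see \cite{EP}, \cite{BCD}, \cite{Pi}, \cite{Ba}; it is combined with the technique of Riedl--Yang in \cite{HKM}. We prove the form of it that we need in Section~\ref{sec.cb}. It remains to find the coefficients of the relation. In Sections~\ref{sec.res} and~\ref{sec.main} we show that, along each component of the curve, they are the values of a rational function of small degree. A count of transcendence degrees forces this function to be constant.

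\section{Forms of top degree}\label{sec.forms}

\noindent
The purpose of this section is to prove a form of Mumford's theorem which holds for generic hypersurfaces in every characteristic.

Let $\F$ be the prime field and $k$ its algebraic closure. We work over an algebraically closed field $\U\supset k$ of infinite transcendence degree. This is no restriction, because the curves we construct are defined over any algebraically closed field over which the given points are defined. Points and forms have coordinates in $\U$, and all other fields that occur are subfields of finite transcendence degree.

\begin{defn}
Let $V$ be a variety over an algebraically closed subfield $K$. The {\it locus} over $K$ of a point $v\in V(\U)$ is the smallest closed $K$-subvariety containing $v$. The point is {\it generic over $K$} if its locus is $V$, and {\it special over $K$} otherwise.
\end{defn}

Let $P=\prod_j\P^{M_j}$ have dimension $N+1\ge3$, and let $\sL$ be the line bundle of multidegree $(b_j)$, where $b_j\ge M_j+1$ for all $j$. Let $G\in H^0(P,\sL)$ be generic over $k$. We regard its zero locus $Y$ as a variety over an algebraically closed field $K\supset k(G)$. It is smooth, and adjunction gives
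\begin{equation}\label{van}
H^0(Y,\Omega^N_Y)\neq0,\qquad H^1(Y,\Omega^N_Y)=0 .
\end{equation}

The next lemma is well known for hypersurfaces in projective space, see \cite{Ko}, \cite{AS}.

\begin{lem}\label{hw}
In characteristic $p$, the space $H^0(Y,\Omega^N_Y)$ is spanned by forms fixed by the Cartier operator $C$.
\end{lem}

\begin{proof}
By Serre duality it is enough to show that Frobenius is bijective on $H^N(Y,\sO_Y)=H^{N+1}(P,\sL^{-1})$. This space has a basis of monomials $y^{-u}$, where $u$ runs through the exponents of multidegree $(b_j)$ with positive entries. The matrix entry $A_{uv}$ of Frobenius is the coefficient of $y^{pu-v}$ in $G^{p-1}$.

We check that $\det(A_{uv})$ is non-zero for the particular polynomial $G=\sum_w t^{|w|^2}y^w$, where $t$ is a variable and $|w|$ is the euclidean norm. If $w_1+\dots+w_{p-1}+v=pu$, then
\[
|w_1|^2+\dots+|w_{p-1}|^2+|v|^2\ge p\,|u|^2,
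\]
with equality only if all the $w_i$ and $v$ are equal to $u$. Hence the matrix $(t^{|v|^2-p|u|^2}A_{uv})$ has entries in $\F[t]$ and is the identity modulo $t$.
\end{proof}

We recall three facts in characteristic $p$.
\begin{itemize}
\item[(a)] For a field $E$, the Milnor group $K^M_N(E)$ has no $p$-torsion \cite{Iz}, and $d\log:K^M_N(E)/p\to\Omega^N_E$ is injective \cite[Sec.~2]{BK}.
\item[(b)] The map $d\log$ identifies the Zariski sheaf $\sK^M_N/p^\nu$ on $Y$ with the restriction of the \'etale sheaf $W_\nu\Omega^N_{\log}$. This follows from the case of fields \cite[Sec.~2]{BK} and the Gersten resolutions \cite{Ke}, \cite{GrS}.
\item[(c)] There are exact sequences of \'etale sheaves \cite[Sec.~1]{CTSS}
\begin{gather*}
0\to\Omega^N_{\log}\to\Omega^N_Y\xrightarrow{1-C}\Omega^N_Y\to0,\\
0\to W_{\nu-1}\Omega^N_{\log}\to W_\nu\Omega^N_{\log}\to\Omega^N_{\log}\to0 .
\end{gather*}
\end{itemize}

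\begin{prop}\label{mumford}
Let $E$ be a finitely generated extension of $K$, let $y_1,\dots,y_r\in Y(E)$ and let $a_1,\dots,a_r\in\Z$. Assume that $\sum a_iy_i$ is equal in $\CH_0(Y_\U)_\Q$ to a rational combination of points which are special over $K$. Then
\[
\sum_i a_i\,y_i^*\omega=0\quad\text{in }\Omega^N_{E/K}\qquad\text{for all }\omega\in H^0(Y,\Omega^N_Y).
\]
In particular, a point of $Y$ which is generic over $K$ is not equivalent to a rational combination of special points.
\end{prop}

\begin{proof}
There are a finitely generated extension $E'/E$, special points $w_j\in Y(E')$, and integers $b>0$ and $a'_j$, such that
\begin{equation}\label{rel}
b\sum a_iy_i=\sum a'_jw_j\quad\text{in }\CH_0(Y_{E'}).
\end{equation}
In characteristic zero, pullback of $\omega$ along a family of zero-cycles depends only on their rational equivalence classes \cite{Mu1}, \cite{Ro}, \cite[Ch.~10]{V3}. One has $w_j^*\omega=0$, and $\Omega^N_{E/K}\to\Omega^N_{E'/K}$ is injective. This settles that case.

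Assume that the characteristic is $p$. By Lemma~\ref{hw} we may suppose $C\omega=\omega$. As $K$ is algebraically closed, $1-C$ is surjective on $H^0(Y,\Omega^N_Y)$. So \eqref{van} and (c) give $H^1_{\text{\'et}}(Y,W_\nu\Omega^N_{\log})=0$, first for $\nu=1$ and then for all $\nu$. By (b) and (c), for every $\nu$ the form $\omega$ lifts to a section $\alpha$ of $\sK^M_N/p^\nu$.

Sending a closed point $y$ to the norm of $y^*\alpha$ defines a homomorphism
\[
\CH_0(Y_{E'})\to K^M_N(E')/p^\nu .
\]
Indeed, let $f$ be a non-zero rational function on a normal proper curve mapping to $Y_{E'}$. Since $\alpha$ is locally a sum of symbols of units, the residue of $\{f,\alpha\}$ at a point $y$ is ${\rm ord}_y(f)\,y^*\alpha$. The norms of these residues add up to zero by Weil reciprocity \cite[Sec.~7.4]{GS}.

The field $K(w_j)$ has transcendence degree less than $N$ over $K$, so $w_j^*\alpha=0$ by (a). Let $\theta\in K^M_N(E)$ represent $\sum a_iy_i^*\alpha$, and let $b'$ be the degree of $E'$ over a purely transcendental extension of $E$. Applying the norm and a specialization to \eqref{rel}, we get
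\[
bb'\theta\in p^\nu K^M_N(E).
\]
The integer $bb'$ does not depend on $\nu$, so we may choose $\nu$ such that $p^\nu$ does not divide it. Since $K^M_N(E)$ has no $p$-torsion, $\theta$ is then divisible by $p$. Thus $\sum a_iy_i^*\omega=d\log\theta=0$.

For the last assertion take $E=K(Y)$ and $\omega\ne0$.
\end{proof}

\section{Extension to higher dimension}\label{sec.ext}

\noindent
Here we prove two dimension counts. Neither involves tangent spaces, so inseparability does not affect them.

\begin{defn}
Let $F$ be a form of degree $d$ in $M+1$ variables with coefficients in a field $E$. Consider the pairs $(G,\varphi)$, where $\varphi:\U^{M+1}\to\U^{M+s+1}$ is linear and injective and $G$ is a form of degree $d$ with $G\circ\varphi=F$. They form an irreducible variety. An {\it $s$-fold extension} of $F$ is a point of this variety which is generic over $\overline E$.
\end{defn}

We always take $E$ large enough to contain all the data under consideration.

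Let $\iota:\U^{j+1}\to\U^{M+1}$ be linear and injective, and put $f=F\circ\iota$. Let $\sF_M$ be the irreducible variety of all such pairs $(F',\iota')$ with $F'\circ\iota'=f$. We write $\delta(F,\iota)$ for the codimension in $\sF_M$ of the locus of $(F,\iota)$ over $\overline{k(f)}$. For $j=0$ the next lemma is the main tool of \cite{RY}.

\begin{lem}\label{drop}
If $(G,\varphi)$ is an $s$-fold extension of $F$, then
\[
\delta(G,\varphi\iota)\le\max(0,\,\delta(F,\iota)-s).
\]
\end{lem}

\begin{proof}
Let $B$ be the locus of $(F,\iota)$. The locus of $(G,\varphi\iota)$ is the closure of the set of all $(G',\varphi'\iota')$ with $(G'\circ\varphi',\iota')\in B$. It is stable under $\GL_{M+s+1}$. Let $B_s$ be its fibre over the standard inclusion of $\Lambda=\U^{j+1}$. This is a closed subset of the affine space $A_s$ of forms which restrict to $f$ on $\Lambda$, and its codimension is $\delta_s=\delta(G,\varphi\iota)$.

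Clearly $\delta_0\le\delta(F,\iota)$. Moreover $B_{s+1}$ contains the preimage of $B_s$ under the restriction $A_{s+1}\to A_s$, so $\delta_{s+1}\le\delta_s$. It suffices to show that equality implies $\delta_s=0$.

Assume equality, and let $B'$ be a component of $B_s$ of codimension $\delta_s$. Its preimage is a component of $B_{s+1}$. It is therefore stable under the connected group of substitutions $y\mapsto y+l$, where $y$ is the last variable and $l$ is a linear form in the other variables which vanishes on $\Lambda$. Apply such a substitution to $F'+yH$, where $F'\in B'$ and $H$ is any form of degree $d-1$ in the other variables, and then put $y=0$. We find $F'+lH\in B'$. The products $lH$ span the forms vanishing on $\Lambda$, so $B'=A_s$.
\end{proof}

From now on $S_e$ denotes the space of forms of degree $e$ on $\P^{n+1}$, the form $F\in S_d$ is generic over $k$, and $X$ is its zero locus.

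\begin{cor}\label{generic}
Let $x\in X$, and let $(G,\varphi)$ be an $s$-fold extension of $F$ with $s\ge n$. Then $G$ is generic over $k$, and $\varphi(x)$ is a generic point of $\{G=0\}$ over $\overline{k(G)}$.
\end{cor}

\begin{proof}
Represent $x$ by a vector which is transcendental over $k(F)$, and view this vector as a map $\iota$ with $j=0$. Then $f=0$ and $\dim\sF_{n+1}=\dim S_d+n+1$, so $\delta(F,\iota)\le n$. Now apply Lemma~\ref{drop}.
\end{proof}

\begin{lem}\label{lift}
Let $V$, $W$ be finite dimensional vector spaces and $A$ a variety over an algebraically closed field $K$. Let $(\theta_a:V\to W)_{a\in A}$ be an algebraic family of linear maps with a common right inverse $\sigma:W\to V$. Let $w\in W(\U)$ be generic over $K$ and let $a\in A(\U)$ be arbitrary. Then there is a $v\in V(\U)$, generic over $K$, with $\theta_a(v)=w$.
\end{lem}

\begin{proof}
Let $B\subset W\times A$ be the locus of $(w,a)$, and put $t=\dim B-\dim W$. The variety
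\[
I=\{(v',a')\in V\times A\ |\ (\theta_{a'}(v'),a')\in B\}
\]
is an affine bundle over $B$, so it is irreducible of dimension $\dim V+t$. The fibre of $I\to V$ over $\sigma(w)$ is the fibre of $B\to W$ over $w$, which is non-empty of dimension $t$. Hence $I\to V$ is dominant. Take for $(v,a)$ a generic point of the fibre of $I\to B$ over $(w,a)$.
\end{proof}

\section{Separation of points}\label{sec.sep}

\noindent
We now show that no point of a relation can be separated from the others by a form of moderate degree.

\begin{thm}\label{sep}
Let $z$ be a relation on $X$ and let $x$ be a point of its support. Let $Q$ be a form which vanishes at all other points of the support. Then $Q(x)=0$ in each of the following cases.
\begin{itemize}
\item[(a)] The form $Q$ is a product of $s$ linear forms, with $0\le s\le d-2n-2$.
\item[(b)] The form $Q$ has degree $e$, with $1\le e\le d/(4n+5)$.
\end{itemize}
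\end{thm}

\begin{proof}
Suppose $Q(x)\ne0$. Let $(G,\varphi)$ be an $n$-fold extension of $F$, so that $G$ is a form in variables $u_0,\dots,u_M$ with $M=2n+1$. Extend $Q$ to $\P^M$. In case (a) we do this by extending its factors $l_1,\dots,l_s$. Let $y$ be a generic vector representing $\varphi(x)$, and let $t_0,t_1,\dots$ be algebraically independent over all these data.

In case (a) put $P=\P^{M+s}$ and $\sL=\sO(d)$, and define $\psi:\P^M\to P$ by
\[
\psi(u)=(u,\,t_1l_1(u),\dots,t_sl_s(u)).
\]
In case (b) put $P=\P^M\times\P^{M+1}$ and $\sL=\sO(d-(M+2)e,\,M+2)$, and define
\[
\psi(u)=(u\,;\ t_0u_0^e,\dots,t_Mu_M^e,\ t_{M+1}Q(u)).
\]
In both cases $\psi$ is a morphism with $\psi^*\sL=\sO(d)$. We have $d\ge M+s+1$, respectively $d\ge(2M+3)e$, so $(P,\sL)$ is as in Section~\ref{sec.forms}. We call {\it extra coordinates} the last $s$ coordinates in case (a), and the last coordinate in case (b).

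Every monomial of degree $d$ in $u$ is the pullback of a section of $\sL$ which does not involve the extra coordinates. In case (a) this is clear. In case (b), any monomial of degree at least $(M+1)e$ is divisible by some $u_i^e$, and we can remove such a factor $M+2$ times.

By Corollary~\ref{generic}, the coordinates of $y'=\psi(y)$ are algebraically independent over $k$. Moreover $G$ is generic over $K_1=\overline{k(y')}$ in the space $W$ of forms vanishing at $y$. Note that $t_0,\dots,t_M\in K_1$ in case (b). Let $V$ be the space of sections of $\sL$ vanishing at $y'$. Let $A$ be the affine space of maps obtained from $\psi$ by replacing the forms in the extra coordinates by arbitrary forms with the same degree and the same value at $y$. Pullback gives a family of maps $V\to W$ over $K_1$, parametrized by $A$. By the preceding paragraph they have a common right inverse.

Lemma~\ref{lift} now yields an $H\in V$, generic over $K_1$, with $H\circ\psi=G$. Thus $H$ is generic over $k$, and $y'$ is a generic point of $Y=\{H=0\}$ over $K=\overline{k(H)}$.

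The morphism $\psi\varphi:X\to Y$ sends $X\cap\{Q=0\}$ into the coordinate hyperplanes, hence to points which are special over $K$. It also sends $h^n$ to a combination of special points. Indeed, in case (a) the image is the class of any line section of $Y$, and in case (b) the class $e\,h^n$ is represented on $X\cap\{Q=0\}$. Pushing $z$ forward, we see that $y'$ is equivalent to a rational combination of special points. This contradicts Proposition~\ref{mumford}.
\end{proof}

\section{Relations on a line}\label{sec.lines}

\noindent
This section contains the proof of Theorem~\ref{LineThm}. Let $d\ge2n+2$, and let $z\neq0$ be a relation with support $\{x_1,\dots,x_r\}$. There is a product of $r-1$ linear forms which vanishes at $x_2,\dots,x_r$ but not at $x_1$. So Theorem~\ref{sep}(a) gives $r\ge d-2n$. Assume from now on that $r\le\max(2,\,2d-4n-3)$.

\medskip

{\em 1st step: The support of $z$ lies on a line $\ell$.}

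\medskip

Compare \cite[Lem.~2.4]{BCD}. Suppose not, so that $3\le r\le 2q+1$ with $q=d-2n-2$. Choose a line containing the largest possible number $\mu$ of points of the support, and a point $x$ of the support outside it. A line through $x$ contains at most $\mu-1$ further points, and also at most $r-\mu$. So it contains at most $q$ of them.

List the points other than $x$ so that those on a common line through $x$ are consecutive. For $1\le i\le q$, group the $i$-th point with the $(i+q)$-th, as far as they exist. Each group lies in a hyperplane which misses $x$. This contradicts Theorem~\ref{sep}(a).

\medskip

Let $\iota:\U^2\to\U^{n+2}$ be a generic parametrization of $\ell$ and put $f=F\circ\iota$. Since $d+1>2n$, the generic hypersurface $X$ contains no line, so $f\ne0$. Let $(G,\varphi)$ be an $s$-fold extension of $F$ with $s=d-n-2\ge n$. Then $Y=\{G=0\}$ is a generic hypersurface of degree $d$ in $\P^{d-1}$.

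\medskip

{\em 2nd step: One has $\delta(G,\varphi\iota)=0$.}

\medskip

Otherwise $\delta(G,\varphi\iota)\le\delta(F,\iota)-s$ by Lemma~\ref{drop}. The dimension of $\sF_M$ exceeds that of the space of forms on $\P^M$ by $2(M+1)-(d+1)$. As $F$ and $G$ are generic, we get
\[
\trdeg_{k(G)}k(G,\varphi\iota)\ \ge\ \trdeg_{k(F)}k(F,\iota)+2s+s\ \ge\ 4+3s .
\]
So the line $\ell'=\varphi(\ell)$ has transcendence degree at least $3s$ over $K_1=\overline{k(G)}$. The points $y_i=\varphi(x_i)$ are algebraic over $K_1(\ell')$, and $y_1$ is generic on $Y$ by Corollary~\ref{generic}. Over $K_1(y_1)$, the line $\ell'$ has transcendence degree at least
\[
3s-(n+s)=2d-3n-4\ge r-1 .
\]

We construct algebraically closed fields $K_1\subset\dots\subset K_r$ such that $y_1$ is generic and $y_2,\dots,y_i$ are special over $K_i$, while $\ell'$ has transcendence degree at least $r-i$ over $K_i(y_1)$. Suppose $K_{i-1}$ is given. The points $y_1$ and $y_i$ span $\ell'$. Hence the locus of $y_i$ over $\overline{K_{i-1}(y_1)}$ has positive dimension, and it meets every hyperplane. A generic hyperplane $H$ through $y_i$ is therefore a generic hyperplane over $\overline{K_{i-1}(y_1)}$. Adjoining $H$ keeps $y_1$ generic, makes $y_i$ special, and lowers the transcendence degree of $\ell'$ by one. So we can take $K_i=\overline{K_{i-1}(H)}$.

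Over $K_r$, the relation $\varphi_*z$ contradicts Proposition~\ref{mumford}.

\medskip

View $z$ as a divisor on $\P^1$ by means of $\iota$, and put
\[
z'=z-\frac{\deg z}{d}\,{\rm div}(f).
\]
We have to show that $z'=0$. Suppose that a point $o$ has coefficient $a\ne0$ in $z'$. Let $j$ be its multiplicity as a root of $f$. Since $\deg z'=0$, one has $1\le j<d$.

\medskip

{\em 3rd step: If a hypersurface $Y_0\subset\P^{d-1}$ of degree $d$ cuts a line in a divisor $j\,y+(d-j)\,y'$, then the point $y$ is a relation on $Y_0$.}

\medskip

We may assume $y\ne y'$. The cycle $z'$ is defined over $\overline{k(f)}$, and its image in $\CH_0(Y)_\Q$ is zero. By the second step and specialization \cite[Sec.~20.3]{Fu}, the cycle $\iota'_*z'$ is zero in $\CH_0(\{G'=0\})_\Q$ for every $(G',\iota')\in\sF_{d-1}$.

Choose coordinates $u,v$ on $\P^1$ with $o=(0:1)$, and put $f_t=t^{-j}f(tu,v)$. This is a polynomial in $t$, and $f_0$ is a non-zero multiple of $u^jv^{d-j}$. Parametrize the given line so that $y=(0:1)$, $y'=(1:0)$, and an equation $G_0$ of $Y_0$ restricts to $f_0$. Extend $u$ and $v$ to linear forms on $\P^{d-1}$, and put $G_t=G_0+f_t-f_0$.

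For $t\ne0$, the image of $z'$ under $(u:v)\mapsto(u:tv)$ is zero in $\CH_0(\{G_t=0\})_\Q$. Specializing to $t=0$ gives $a(y-y')=0$ in $\CH_0(Y_0)_\Q$. As $j\,y+(d-j)\,y'$ is a relation, so is $y$.

\medskip

{\em 4th step: End of the proof.}

\medskip

Let $y$ be a generic point of $Y$ over $K_1$. In affine coordinates centred at $y$, write $G=G^{(1)}+\dots+G^{(d)}$ with $G^{(i)}$ homogeneous of degree $i$. Consider the map
\[
\A^{d-1}\to\A^d,\qquad w\mapsto\sum_{i=1}^d G^{(i)}(w)\,u^i ,
\]
whose target is the space of polynomials in $u$ of degree at most $d$ without constant term. The polynomials $u^j(\alpha+\beta u)^{d-j}$ form a closed irreducible surface through the origin. Its preimage has dimension at least $(d-1)-(d-2)=1$ at the origin, so it contains some $w\ne0$.

The line through $y$ in the direction $w$ is either contained in $Y$, or it is as in the third step. In the first case $y$ is equivalent to a point of a coordinate hyperplane. In the second case $y$ is a relation. Both contradict Proposition~\ref{mumford}. Hence $z'=0$.

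Finally, the difference of two distinct points has degree zero, so it is not a multiple of $X\cdot\ell$. This proves Theorem~\ref{LineThm}.\qed

\section{Cayley--Bacharach sets}\label{sec.cb}

\noindent
Our goal here is to place the support of a short relation on a curve of small degree, and to see how such a curve meets $X$. For a closed subset $W\subset\P^{n+1}$, let $h_W(t)$ be the number of conditions which $W$ imposes on $S_t$.

\begin{lem}\label{cb}
Let $t\ge1$, and let $Z\subset\P^{n+1}$ consist of $r<\binom{t+2}{2}$ points. Assume that every form of degree $(n+1)t$ which vanishes at all but one point of $Z$ vanishes on $Z$. Then $Z$ lies on a reduced curve of degree at most $2r/t$.
\end{lem}

\begin{proof}
Let $I\subset S_t$ be the space of forms vanishing on $Z$. Every closed subset $W$ of its base locus has $h_W(t)\le r$. A surface has a finite linear projection onto $\P^2$, so it imposes at least $\binom{t+2}{2}$ conditions. Thus the base locus has dimension at most one. Let $\Gamma$ be the union of its one-dimensional components and $m=\deg\Gamma$. Lemma~\ref{proj} gives $m\le t$ and $r\ge m(2t+3-m)/2\ge mt/2$.

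It remains to show that $Z\subset\Gamma$. Any $n$ general members of $I$ cut out a complete intersection curve $C$, with $\omega_C=\sO_C(nt-n-2)$. Choose $f\in I$ which vanishes on no component of $C$ outside $\Gamma$, and let $D\subset C$ be its zero scheme. The sheaf $\sI_{D/C}((n+1)t)$ is a quotient of $\sO_C(nt)$, so its $H^1$ vanishes. Hence both restriction maps
\[
S_{(n+1)t}\to H^0(C,\sO((n+1)t))\to H^0(D,\sO((n+1)t))
\]
are surjective. We have $Z\subset D$, and a point $x\in Z\setminus\Gamma$ would be isolated in $D$. There would then be a form of degree $(n+1)t$ vanishing on $Z\setminus\{x\}$ but not at $x$.
\end{proof}

Put $\rho=(n+1)(4n+5)$.

\begin{thm}\label{support}
In any characteristic, a relation on $X$ which involves $r\le d^2/2\rho^2$ points is supported on a reduced curve of degree at most $4\rho r/d$.
\end{thm}

\begin{proof}
We may assume $r\ge1$, so $d\ge\rho$. Put $t=\lfloor d/\rho\rfloor$. Then $t\ge d/2\rho$ and $r<\binom{t+2}{2}$. By Theorem~\ref{sep}(b), the support satisfies the hypothesis of Lemma~\ref{cb}.
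\end{proof}

\begin{lem}\label{curve}
Let $\Gamma\subset\P^{n+1}$ be an integral curve of degree $m$, with $(2n+4)m<d$. Put $\mu=(2n+4)m^2$. There is a field $k_\Gamma$, generated over $k$ by $2(n+1)m^2$ elements, with the following properties.
\begin{itemize}
\item[(a)] The curve $\Gamma$ is defined over $\overline{k_\Gamma}$ and is not contained in $X$.
\item[(b)] The points of $X\cap\Gamma$ generate an extension of $k_\Gamma$ of transcendence degree at least $dm-\mu$.
\item[(c)] In the cycle $X\cdot\Gamma$, at most $\mu$ points are multiple and at least $dm-2\mu$ points are simple. The simple points are separable algebraic over $k_\Gamma(F)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $k_\Gamma$ be generated by affine coordinates of $m^2+1$ points of $\Gamma$. By B\'ezout's theorem, the forms of degree $m$ through these points are exactly those vanishing on $\Gamma$. So this space of forms is defined over $k_\Gamma$. It cuts out $\Gamma$ as a set, and as a scheme at the smooth points of $\Gamma$; the cones over $\Gamma$ already suffice, see \cite[proof of Thm.~1]{Mu2}.

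By Lemma~\ref{proj}, $h_\Gamma(d)\ge dm-m^2$. Since $F$ is generic over $k$, its restriction to $\Gamma$ has transcendence degree at least $dm-(2n+3)m^2>0$ over $\overline{k_\Gamma}$. This proves (a). The restriction is determined up to a scalar by its divisor on the normalization of $\Gamma$, which gives (b).

In particular, $X\cdot\Gamma$ has degree $dm$ and at least $dm-\mu$ distinct points. This gives the two counts in (c). A simple point is a smooth point of $\Gamma$ at which $X$ is transversal. It is thus a reduced isolated point of a scheme defined over $k_\Gamma(F)$, so it is separable over this field.
\end{proof}

\begin{cor}\label{genus}
There is an $\ve>0$, depending only on $n$, such that in any characteristic every integral curve $C\subset X$ has geometric genus $g\ge\ve d^2-1$.
\end{cor}

\begin{proof}
Suppose $\nu=g+1\le\ve d^2$, with $\ve$ small. On the normalization of $C$ fix a point $x_0$. Let $A$ be a sum of $2\nu$ independent generic points over a field of definition of $C$ which contains $k(F)$. By Riemann--Roch, $A$ is linearly equivalent to $A'+(2\nu-g)x_0$, with $A'$ effective of degree $g$.

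This gives a relation on $X$ with at most $3\nu$ points, at least $\nu$ of which come from $A$. By Theorem~\ref{support} they lie on a curve of degree $m\le12\rho\nu/d\le12\rho\ve d$. Apply Lemma~\ref{curve}(a) to its components. It shows that the transcendence degree of these points over $k(F)$ is at most
\[
2(n+1)m^2\le 288(n+1)\rho^2\ve\,\nu<\nu,
\]
which is absurd.
\end{proof}

\section{Linear equations for the coefficients}\label{sec.res}

\noindent
Theorem~\ref{sep} restricts the support of a relation. We now derive linear equations for its coefficients. For this, all the points have to move separably on one generic hypersurface. This requirement is the source of the exponent $3/2$ in Theorem~\ref{MainThm}.

\begin{prop}\label{weights}
Let $x_1,\dots,x_r\in X$ be represented by vectors with coordinates in a finitely generated extension $E$ of $k(F)$. In characteristic zero put $c=0$. In characteristic $p$ assume that $E$ is finite and separable over a field generated over $k(F)$ by $c$ elements. Put $\kappa=d-2n-2-c$. Then there are $\lambda_1,\dots,\lambda_r\in\U^\times$ such that every relation $\sum a_ix_i$ with $a_i\in\Z$ satisfies
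\[
\sum_i a_i\lambda_i\,g(x_i)=0\qquad\text{for all }g\in S_\kappa .
\]
\end{prop}

\begin{proof}
We may assume $\kappa\ge0$. Let $T$ be a smooth $k$-variety with function field $E$, on which $F$ and the $x_i$ are regular and nowhere zero. Let $\tau\in T(\U)$ be the generic point given by $E\subset\U$. The differential of $F:T\to S_d$ at $\tau$ has rank at least $\dim S_d-c$. In characteristic $p$ this holds because its kernel is dual to $\Omega^1_{E/k(F)}$.

Put $s=n+c$ and $M=n+1+s$. Let $T^+$ be the variety of triples $(\tau',G,\varphi)$, where $\tau'\in T$, the map $\varphi:\U^{n+2}\to\U^{M+1}$ is linear and injective, and $G\circ\varphi=F(\tau')$. It is smooth and irreducible. Let $\sY\to\P^M$ be the vector bundle of pairs $(G,y)$ with $G(y)=0$, and let $\sX\to\P^{n+1}$ be its analog. We claim that each map
\[
\pi_i:T^+\to\sY,\qquad(\tau',G,\varphi)\mapsto(G,\varphi(x_i(\tau')))
\]
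is generically smooth.

We compute the differential at a point $(\tau,G,\varphi)$, where $\varphi$ is the standard inclusion and $G=F+\sum_{j=1}^su_jH_j$. Here the $u_j$ are the new variables and $H_j\in S_{d-1}$. By $\GL_{M+1}$-equivariance, the image of $d\pi_i$ maps onto the tangent space of $\P^M$. So we have to show that it contains every form vanishing at $x_i$. It contains the following forms.
\begin{itemize}
\item[(1)] All forms in the ideal $(u_1,\dots,u_s)$. Here one varies only $G$.
\item[(2)] The forms $lH_j$, where $l\in S_1$ and $l(x_i)=0$. Here one moves $\varphi$ to the graph $u_j=-\epsilon l$ and $G$ to $G+\epsilon lH_j$, with $\epsilon^2=0$.
\item[(3)] A subspace of codimension at most $s$ in $\{F'\in S_d\ |\ F'(x_i)=0\}$.
\end{itemize}
To see (3), consider the subspace of the tangent space of $\sX$ at $(F,x_i)$ obtained by varying $\tau$ and by the action of $\GL_{n+2}$. Its vectors lift to $T^+$. It has codimension at most $n+c$, since $\dim\sX=\dim S_d+n$. It maps onto the tangent space of $\P^{n+1}$, so its intersection with the fibre has the same codimension.

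The products $lH$ with $l(x_i)=0$ and $H\in S_{d-1}$ span the forms of $S_d$ vanishing at $x_i$. So we can choose $H_1,\dots,H_s$ successively such that each enlarges the subspace (3), until it is the whole space. This proves the claim.

Now let $(\tau,G,\varphi)$ be a generic point of $T^+$ above $\tau$. Put $K=\overline{k(G)}$, $Y=\{G=0\}$, $y_i=\varphi(x_i)$ and $E^+=KE(\varphi)$. By the claim and base change to $K$, the form $G$ is generic, and each $y_i$ makes $E^+$ a separable extension of $K(Y)$. One has $\Omega^{M-1}_Y=\sO_Y(\kappa)$. If $\omega_g$ is the form corresponding to a polynomial $g$ of degree $\kappa$ over $K$, then
\[
y_i^*\omega_g=g(y_i)\,\eta_i,\qquad 0\ne\eta_i\in\Omega^{M-1}_{E^+/K},
\]
where $\eta_i$ does not depend on $g$.

Choose an $E^+$-linear form which takes non-zero values $\lambda_i$ on all the $\eta_i$. By Proposition~\ref{mumford}, every relation satisfies $\sum a_i\lambda_ig(y_i)=0$. By linearity this holds for $g$ over $\U$ as well, and the forms $g\circ\varphi$ exhaust $S_\kappa$.
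\end{proof}

\section{Relations on a curve}\label{sec.main}

\noindent
We determine all relations among the points in which $X$ meets a curve of small degree. Together with Theorem~\ref{support}, this gives Theorem~\ref{MainThm}.

\begin{thm}\label{oncurve}
Let $\Gamma\subset\P^{n+1}$ be a reduced curve of degree $m$ with components $\Gamma_1,\dots,\Gamma_J$. Put $c=0$ in characteristic zero and $c=(n+1)(2n+6)m^2$ in characteristic $p$. Assume
\begin{equation}\label{bound}
d>(4n+13)m+4n+2c+1 .
\end{equation}
Then every relation supported on $X\cap\Gamma$ is a rational combination of the cycles $X\cdot\Gamma_j$.
\end{thm}

\begin{proof}
Put $m_j=\deg\Gamma_j$, $\mu_j=(2n+4)m_j^2$ and $Z=X\cap\Gamma$. Adjoin to $k(F)$ the fields $k_{\Gamma_j}$ of Lemma~\ref{curve} and affine coordinates of the multiple points of the $X\cdot\Gamma_j$. This takes at most $(n+1)(2n+6)m^2$ elements, and all points of $Z$ are separable over the resulting field. So Proposition~\ref{weights} applies to $Z$. Let $\kappa$ and $(\lambda_x)_{x\in Z}$ be as there, and put
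\[
\sR=\Big\{a\in\F^Z\ \Big|\ \sum_{x\in Z}a_x\lambda_x\,g(x)=0\text{ for all }g\in S_\kappa\Big\}.
\]

The relations with integer coefficients form a saturated subgroup $R\subset\Z^Z$. Hence $R\otimes\F$ injects into $\sR$. Let $b_j\in\sR$ be the image of $X\cdot\Gamma_j$. We show that the $b_j$ form a basis of $\sR$. This implies that $R$ has rank $J$ and that the $X\cdot\Gamma_j$ form a basis of $R\otimes\Q$.

Choose a projection $\pi$ to $\P^2$ as in Lemma~\ref{proj}, and let $f_j$ be an equation of $C_j=\pi(\Gamma_j)$. Let $f_j'$ be a non-zero partial derivative of $f_j$, and put
\[
q_j=f_j'\prod_{i\ne j}f_i .
\]
This form has degree $m-1$, so it has at most $m_jm$ zeros on $C_j$. Let $D_j$ be the set of $x\in Z$ with $q_j(\pi x)\ne0$. These points lie on $\Gamma_j$ and on no other component, and they map to distinct smooth points of $C_j$. Call a point of $D_j$ {\it good} if it is simple in $X\cdot\Gamma_j$. By Lemma~\ref{curve}(c),
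\begin{gather}
\#\{\text{good points of }D_j\}\ \ge\ m_j\big(d-(4n+9)m\big)>0,\label{good}\\
\#\{x\in Z\ |\ \pi x\in C_j,\ x\text{ is not a good point of }D_j\}\ \le\ (2n+5)m_jm.\label{bad}
\end{gather}
By \eqref{good} the $b_j$ are linearly independent. Let $a\in\sR$.

\medskip

{\em 1st step: For each $j$, the function $a$ is constant on the good points of $D_j$.}

\medskip

The two vectors $(a_x\lambda_xq_j(\pi x))_x$ and $(b_{j,x}\lambda_xq_j(\pi x))_x$ are supported on $D_j$. They annihilate the forms of degree $\kappa-m+1$ on $\P^2$. By Lemma~\ref{plane}(a), they are the residues of two sections $\sigma$ and $\sigma_0$ of
\[
\omega_{C_j}(\pi D_j)\otimes\sO(m-1-\kappa).
\]
As $\#D_j\le dm_j$, this line bundle has degree at most $\beta=m_j(2m+2n+c)$.

The section $\sigma_0$ does not vanish at the good points. So $\phi=\sigma/\sigma_0$ is a rational function of degree at most $\beta$ on the normalization of $C_j$, and $\phi(\pi x)=a_x$ for every good point $x$.

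Suppose that $\phi$ is not constant. It is determined by its zeros, its poles and a scalar, so it is defined over an extension of $\overline{k_{\Gamma_j}}$ of transcendence degree at most $2\beta+1$. The values $a_x$ lie in the prime field. Hence all good points of $D_j$ are algebraic over this extension. Lemma~\ref{curve}(b) and \eqref{bad} now give
\[
dm_j-\mu_j\le2\beta+1+(2n+5)m_jm .
\]
After division by $m_j$ this contradicts \eqref{bound}.

\medskip

Subtracting a combination of the $b_j$, we may assume that $a$ vanishes at all good points.

\medskip

{\em 2nd step: One has $a=0$.}

\medskip

Otherwise, let $j$ be minimal such that $\pi$ maps the support of $a$ into $C_1\cup\dots\cup C_j$. The vector with entries $a_x\lambda_x\prod_{i<j}f_i(\pi x)$ is non-zero, and it annihilates the forms on $\P^2$ of some degree at least $\kappa-m$. Its support is contained in the set \eqref{bad}. Lemma~\ref{plane}(b) gives
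\[
(2n+5)m_jm\ \ge\ m_j(\kappa-m+3-m_j),
\]
so $d\le(2n+7)m+2n+c$. This again contradicts \eqref{bound}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainThm}]
By \eqref{abel}, (b) implies (a). Let $z\ne0$ be a relation. Then $r\ge1$, so $d\ge\ve^{-1/2}$. By Theorem~\ref{support}, for small $\ve$ the support of $z$ lies on a reduced curve of degree $m\le4\rho r/d$. Thus $m\le4\rho\ve d$, and in characteristic $p$ we also have $m^2\le16\rho^2\ve^2d$.

If $\ve$ is small enough in terms of $n$, then \eqref{bound} holds and $(4n+9)m\le d/2$. Theorem~\ref{oncurve} gives $z=X\cdot\gamma$ with $\gamma=\sum\alpha_j\Gamma_j$. The number $\alpha_j$ is the coefficient of $z$ at each good point of $D_j$, so it is an integer if $z$ has integer coefficients. Finally, \eqref{good} gives
\[
r\ \ge\ \frac d2\sum_{\alpha_j\ne0}m_j .\qedhere
\]
\end{proof}

The last proposition shows that the quadratic range cannot be exceeded.

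\begin{prop}\label{sharp}
Let $d\ge2n+2$ and $g=\binom{d-1}{2}$. For every $m$ there is a relation on $X$, involving at most $g+1$ points, which is not of the form $X\cdot\gamma$ with $\gamma$ supported on a curve of degree at most $m$ having no component in $X$.
\end{prop}

\begin{proof}
Let $C\subset X$ be a smooth plane section, which has genus $g$, and fix $x_0\in C$. The tuples $(x_1,\dots,x_g)$ for which $\sum x_i-gx_0$ is torsion in the Jacobian are dense in $C^g$. For these tuples, $\sum x_i-gx_0$ is a relation on $X$.

Let $\Sigma\subset C^g$ be the set of tuples for which $\sum x_i-gx_0=X\cdot\gamma$ with $\gamma$ as in the statement. Curves of degree at most $m$ form a bounded family. Whether suitable coefficients for $\gamma$ exist depends only on the multiplicities and coincidences among the $x_i$ and the points of the $X\cdot\Gamma_j$. So $\Sigma$ is constructible.

If the proposition were false, $\Sigma$ would contain a dense open set, hence two tuples which differ in exactly one entry. Two distinct points of $X$ would then have the same class, contrary to Theorem~\ref{LineThm}.
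\end{proof}

\appendix

\section{Plane curves}

\noindent
For reference we record two elementary facts about curves.

\begin{lem}\label{proj}
Let $\Gamma\subset\P^{n+1}$ be a reduced curve of degree $m$ and let $Z\subset\Gamma$ be finite. There is a linear projection $\pi$ to $\P^2$, defined over $k$, which is regular on $\Gamma$, is injective on $Z$, and maps $\Gamma$ birationally onto a curve of degree $m$. Consequently
\[
h_\Gamma(t)\ge\binom{t+2}{2}\ \text{ if }t<m,\qquad h_\Gamma(t)\ge\frac{m(2t+3-m)}{2}\ \text{ if }t\ge m .
\]
\end{lem}

\begin{proof}
Choose a smooth point of $\Gamma$ on each component. Consider the closed cones over $\Gamma$ with these vertices, which contain the tangent lines at the vertices, together with the lines joining two points of $Z$. Their union has dimension at most two. As $k$-points are dense in the Grassmannian, some linear space of codimension three defined over $k$ misses this union. Projection from it has the required properties. The inequalities follow by pulling back forms from $\P^2$.
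\end{proof}

\begin{lem}\label{plane}
Let $C\subset\P^2$ be an integral curve of degree $m$, and let $D\subset C$ be a finite reduced subscheme. Let $v$ be a linear form on $H^0(D,\sO(\kappa))$ which annihilates all forms of degree $\kappa$.
\begin{itemize}
\item[(a)] If $D$ lies in the smooth locus, then $v$ is given by the residues of a section of $\omega_C(D)\otimes\sO(-\kappa)$.
\item[(b)] If $v\ne0$, then $\#D\ge m(\kappa+3-m)$.
\end{itemize}
\end{lem}

\begin{proof}
Forms of degree $\kappa$ map onto $H^0(C,\sO(\kappa))$. So $v$ comes from a linear form on $H^1(C,\sI_D(\kappa))$. By Serre duality this is a homomorphism $\sI_D(\kappa)\to\omega_C=\sO_C(m-3)$, which proves (a). If $v\ne0$, the homomorphism is injective with finite cokernel. Comparing Euler characteristics gives $\kappa m-\#D\le m(m-3)$.
\end{proof}

\end{document}
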